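\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\repname}{}
\newtheorem*{repinner}{\repname}
\newenvironment{restate}[2]{\renewcommand{\repname}{#1 \ref{#2}}\begin{repinner}}{\end{repinner}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\conc}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\saw}[1]{(\!(#1)\!)}

\begin{document}

\title[First-order signatures of double twist knots]{First-order signatures of double twist knots and the linear independence of the twist knots}
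\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the first-order von Neumann $\rho$-invariants of all genus one two-bridge knots in closed form. As an application, we prove that the twist knots other than the unknot, the figure eight knot and the stevedore knot are linearly independent in the topological concordance group, and even in the topological rational concordance group. More generally, we determine every concordance relation among genus one two-bridge knots.
\end{abstract}

\maketitle

\section{Introduction}

Classical signatures say nothing about a knot of finite algebraic concordance order. In the topological category such knots are usually studied through metabelian invariants, and the twist knots are the oldest test case. Davis \cite{D1} reduced the independence of the twist knots of algebraic order two or four to the nonvanishing of a metabelian invariant $\rho^1$. In \cite{D2} he estimated $\rho^1$ by means of a derivative link, and proved that the twist knots of algebraic order two are linearly independent with twelve possible exceptions.

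In this paper we replace the estimate by an exact formula, which holds for every genus one two-bridge knot regardless of its algebraic order. We also show that in a slice connected sum of genus one knots, these invariants must cancel in pairs. Together the two results settle the independence problem for the whole family of twist knots, and determine the subgroup of the concordance group generated by the genus one two-bridge knots.

\subsection{Background and statement of results}

We write $\conc$ for the group of knots modulo locally flat concordance. A knot is \textbf{rationally slice} if it bounds a locally flat disk in a topological rational homology $4$-ball, and $\conc_\Q$ is the quotient of $\conc$ by the rationally slice knots. Zero surgery on $K$ is denoted $M(K)$.

Let $U\cup C_1\cup C_2$ be the Borromean rings and let $m,n$ be integers. Surgery on $C_1$ and $C_2$ with coefficients $-1/m$ and $-1/n$ gives $S^3$, and turns $U$ into the \textbf{double twist knot} $K(m,n)$. This knot bounds a plumbing of two unknotted annuli with $m$ and $n$ full twists, with Seifert matrix $\left(\begin{smallmatrix}m&1\\0&n\end{smallmatrix}\right)$. Its Alexander polynomial is $\Delta_{mn}$, where
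\[
\Delta_N(t)=1-N(1-t)(1-t^{-1}).
\]
The knots $K(m,n)$ with $mn\neq0$ are exactly the two-bridge knots of genus one. They are invertible, $K(m,n)=K(n,m)$, and the mirror image of $K(m,n)$ is $K(-m,-n)$. As in \cite{D2}, the \textbf{$n$-twist knot} is $T_n=K(n,-1)$. Thus $T_0$ is the unknot, $T_1$ is the figure eight knot and $T_2$ is the stevedore knot.

Put $\Lambda=\Q[t^{\pm1}]$, and let $A(K)=H_1(M(K);\Lambda)$ be the rational Alexander module. Let $\pi=\pi_1(M(K))$. For a submodule $Q\subseteq A(K)$, let $\pi_Q$ be the preimage of $Q$ under $[\pi,\pi]\to A(K)$, and set
\[
\rho(K,Q)=\rho^{(2)}\big(M(K),\ \pi\to\pi/\pi_Q\big).
\]
For isotropic $Q$ these are the first-order signatures of Cochran, Harvey and Leidy \cite{CHL}. The two extreme cases are $\rho^1(K)=\rho(K,0)$ and $\rho^0(K)=\rho(K,A(K))$. The latter is the average of the Levine--Tristram signature over the circle \cite[Proposition 5.1]{COT2}. Our first result computes $\rho(K(m,n),Q)$ for every proper submodule $Q$.

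\begin{restate}{Theorem}{formula}
Let $K=K(m,n)$ with $mn\ne0$.
\begin{enumerate}
\item $\displaystyle\rho^1(K)=\frac13\Big(m+n+\frac1m+\frac1n\Big)$.
\item $A(K)$ has a nonzero proper submodule if and only if $mn=-h(h+1)$ for an integer $h\geq1$. In that case assume $m>0$, and write $m=ab$, $-n=a'b'$, $h=aa'$, $h+1=bb'$ with $a,a',b,b'$ positive integers. For each nonzero proper submodule $Q$,
\[
\rho(K,Q)=\frac13\Big(m+n+\Big(\frac1a+\frac1{a'}\Big)\Big(\frac1b-\frac1{b'}\Big)\Big).
\]
\end{enumerate}
\end{restate}

In particular $\rho^1(T_n)=(n-1)^2/(3n)$ for $n\neq0$. Our second result turns such computations into independence statements, even among knots which share an Alexander polynomial or are algebraically slice.

\begin{restate}{Theorem}{pairing}
Let $K_1,\dots,K_s$ be knots whose Alexander polynomials have degree two, and suppose that $K_1\#\cdots\#K_s$ is rationally slice. Assume that $\rho(K_1,Q)\neq\rho^0(K_1)$ for every proper submodule $Q$ of $A(K_1)$. Then some $K_j$ with $j\neq1$ has the same Alexander polynomial as $K_1$ and satisfies
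\[
\rho^1(K_1)+\rho^1(K_j)=\rho^0(K_1)+\rho^0(K_j).
\]
\end{restate}

Some relations among double twist knots are easy to see. The knot $K(m,n)$ is ribbon when $m+n=\pm1$, and it is amphichiral when $m+n=0$. Up to mirror image, every other nontrivial double twist knot appears in the family
\[
\D=\{K(m,n)\ :\ m\geq n,\ mn\ne0,\ m+n\geq2\}.
\]
There are no further relations.

\begin{restate}{Theorem}{main}
The subgroup of $\conc$ generated by the double twist knots is
\[
\bigoplus_{K\in\D}\Z\langle K\rangle\ \oplus\ \bigoplus_{m\geq1}\Z_2\langle K(m,-m)\rangle .
\]
Its image in $\conc_\Q$ is free abelian with basis $\D$.
\end{restate}

\begin{restate}{Corollary}{twist}
The twist knots $T_n$ with $n\in\Z\setminus\{0,1,2\}$ are linearly independent in $\conc_\Q$, and hence in $\conc$.
\end{restate}

The three exclusions are necessary, since $T_0$ and $T_2$ are slice and $T_1$ has order two. Of the twelve possible exceptions in \cite{D2}, only $n=1$ is an actual exception.

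We recall what was known. Casson and Gordon \cite{CG} proved that $T_0$ and $T_2$ are the only slice twist knots. Infinite independent families were found by Jiang \cite{Jiang} among the algebraically slice twist knots, by Livingston and Naik \cite{LN1,LN2} among those of algebraic order four, and by Tamulis \cite{Tam} and Davis \cite{D1,D2} among those of algebraic order two. S.-G. Kim \cite{Kim} proved that all but finitely many algebraically slice twist knots are independent, and that no nontrivial combination of the knots in Corollary~\ref{twist} is ribbon. The order of an individual twist knot is treated by Iltgen \cite{Ilt}, through a lower bound on the stable four-genus. Independence in the \emph{smooth} concordance group follows from the work of Lisca \cite{Lisca}. In the rational setting, Lee \cite{Lee1} found an infinite family of twist knots that is independent in $\conc_\Q$. In \cite{Lee2} he determined which double twist knots are smoothly rationally slice, and obtained a partial topological result for twist knots. Theorem~\ref{main} gives the topological version of that classification.

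Several ingredients of our proofs are borrowed. The use of primary decomposition to isolate an Alexander polynomial comes from \cite{Kim,KK,D1}, and its adaptation to rational concordance from \cite{Cha,Lee1}. Two devices are adapted from \cite{D2}: doubling a link component to move a character into the range of the Cimasoni--Florens formula, and enlarging a residually finite group so that a $3$-manifold bounds over it.

\subsection{Signatures and $\rho$-invariants}\label{facts}

Let $W$ be a compact oriented $4$-manifold and let $\phi:\pi_1(W)\to\Gamma$ be a homomorphism. The sum of the invariants $\rho^{(2)}$ of the components of $\partial W$ is $\sigma^{(2)}(W,\phi)-\sigma(W)$. The invariant $\rho^{(2)}(M,\phi)$ depends only on $M$ and $\ker\phi$ \cite[Proposition 5.13]{COT1}.

We write characters additively, with values in $\R/\Z$. For a character $\chi$ of $H_1(W)$, the sum of the unitary invariants $\rho(\,\cdot\,,\chi)$ of the components of $\partial W$ is $\sigma(W,\chi)-\sigma(W)$. These are the sign conventions of \cite{D2}. If $\Gamma$ is finite and $\widetilde W$ is the associated, possibly disconnected, cover, then $\sigma^{(2)}(W,\phi)=\sigma(\widetilde W)/|\Gamma|$. If $\Gamma$ is also abelian, then $\sigma(\widetilde W)=\sum_\chi\sigma(W,\chi\circ\phi)$, summed over the characters of $\Gamma$.

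We rely on three published results. The first is the approximation theorem of L\"uck and Schick.

\begin{proposition}[{\cite[Theorem 0.1]{LS}}]\label{approx}
Let $\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ be finite index normal subgroups of $\Gamma$ with trivial intersection, and let $\phi_k$ be the composition of $\phi:\pi_1(W)\to\Gamma$ with $\Gamma\to\Gamma/\Gamma_k$. Then $\sigma^{(2)}(W,\phi)=\lim_k\sigma^{(2)}(W,\phi_k)$.
\end{proposition}

The second is the surgery formula of Cimasoni and Florens. A \textbf{C-complex} for a link $L$ is a union $S$ of Seifert surfaces, one for each component, which meet only in clasps and have no triple points. The multivariable signature $\sigma_L(\omega)$ is the signature of a Hermitian form on $H_1(S;\mathbb C)$ \cite[Section 2]{CF}. All we need about it is that
\begin{equation}\label{betti}
|\sigma_L(\omega)|\leq b_1(S).
\end{equation}

\begin{proposition}[{\cite[Theorem 6.7]{CF}; see also \cite{Tof}}]\label{CFthm}
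Let $Y$ be the result of surgery on an oriented, integrally framed link $L$ with linking matrix $E=(e_{ij})$. Let $\chi$ be a character of $H_1(Y)$ which sends the $i$th meridian to $\theta_i=n_i/q$, where $0<n_i<q$ and $n_i$ is prime to $q$. Put $\omega=(e^{2\pi\sqrt{-1}\theta_i})_i$. Then
\[
\rho(Y,\chi)=\sigma_L(\omega)-\sign E-\sum_{i<j}e_{ij}+2\sum_{i,j}(1-\theta_i)\theta_je_{ij}.
\]
\end{proposition}

Define functions on $\R/\Z$ by $\beta(\theta)=\theta(1-\theta)$ and $\saw\theta=\theta-\frac12$ for $0<\theta<1$, and $\beta(0)=\saw0=0$. Collecting the terms with $i\neq j$ puts the formula in the form
\begin{equation}\label{CFform}
\rho(Y,\chi)=\sigma_L(\omega)-\sign E+2\sum_ie_{ii}\beta(\theta_i)-4\sum_{i<j}e_{ij}\saw{\theta_i}\saw{\theta_j}.
\end{equation}

The third is the slice obstruction of Cochran, Orr and Teichner. For $c\geq1$, let $A_c(K)$ be the first homology of $M(K)$ with coefficients in $\Lambda$, where the meridian acts by $t^c$. It is obtained from $A(K)$ by extending scalars along $t\mapsto t^c$, and it contains $A(K)$. It carries a nonsingular Blanchfield form $\Bl$, and connected sums of knots give orthogonal direct sums.

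\begin{proposition}[{\cite[Theorems 4.2 and 4.4]{COT1}; see also \cite[Chapter 5]{Cha}}]\label{COTthm}
Let $W$ be the exterior of a locally flat disk bounded by $J$ in a rational homology ball. Identify $H_1(W)/\text{torsion}$ with $\Z$ so that the meridian represents an integer $c\geq1$.
\begin{enumerate}
\item The kernel $P$ of $A_c(J)\to H_1(W;\Lambda)$ satisfies $P=P^\perp$.
\item If $\Gamma$ is poly-torsion-free-abelian and $\phi:\pi_1(M(J))\to\Gamma$ extends over $\pi_1(W)$, then $\rho^{(2)}(M(J),\phi)=0$.
\end{enumerate}
\end{proposition}

\subsection{Organization of the paper}

In Section~\ref{sec:covers} we describe the cyclic covers of $M(K(m,n))$ as surgeries on closed chains of unknots. In Section~\ref{sec:unitary} we show that their unitary $\rho$-invariants are sums of local terms, up to a controlled error. In Section~\ref{sec:L2} we average over characters and pass to a limit in which the error disappears, proving Theorem~\ref{formula}. Section~\ref{sec:pairs} proves Theorem~\ref{pairing} and is independent of Sections~\ref{sec:covers}--\ref{sec:L2}. The application to concordance is in Section~\ref{sec:app}.

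\section{The cyclic covers of zero surgery on a double twist knot}\label{sec:covers}

In Sections~\ref{sec:covers}--\ref{sec:L2} we fix nonzero integers $m,n$, and write $K=K(m,n)$, $M=M(K)$ and $N=mn$.

Let $D_i$ be a meridian of the component $C_i$ of the Borromean rings. By the slam-dunk move \cite[Section 5.3]{GS}, $M$ is surgery on
\[
U\cup C_1\cup C_2\cup D_1\cup D_2\quad\text{with framings }0,\,0,\,0,\,m,\,n.
\]
The meridian $\mu$ of $U$ is a meridian of $K$. The exterior $V$ of $U$ is a solid torus, in which $C_1\cup C_2$ is the Bing double of the core. So $C_1$ and $C_2$ bound disks in $V$ which meet in two clasps of opposite signs, and a loop in these disks passing once through each clasp generates $\pi_1(V)$. Each $D_i$ bounds a small disk which meets the disk of $C_i$ in one clasp.

The four disks lift to the infinite cyclic cover of $V$. Denote the lifted curves by $C_i^j=t^jC_i^0$ and $D_i^j=t^jD_i^0$. We index and orient them so that
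\begin{equation}\label{links}
\lk(D_i^j,C_i^j)=1,\qquad\lk(C_1^j,C_2^j)=1,\qquad\lk(C_1^j,C_2^{j+1})=-1.
\end{equation}
For each pair in \eqref{links} the two disks meet in one clasp, and all other pairs of disks are disjoint. Since the disks lift, the framings are unchanged: $0$ on $C_i^j$, $m$ on $D_1^j$ and $n$ on $D_2^j$. Let $x_i$ be the meridian of $D_i^0$ and $y_i$ the meridian of $C_i^0$.

\begin{lemma}\label{module}
The module $H_1(M;\Z[t^{\pm1}])$ is isomorphic to $\Z[t^{\pm1}]/(\Delta_N)$, with generator $y_2$. In it,
\begin{equation}\label{relations}
y_1=-mx_1,\qquad y_2=-nx_2,\qquad y_1=m(1-t)y_2.
\end{equation}
Each of $x_1,x_2,y_1,y_2$ generates the rational module $A(K)$.
\end{lemma}

\begin{proof}
The module is generated by $x_1,x_2,y_1,y_2$. The surgery on $U$ adds no relation, since the longitude of $U$ is null-homologous in the cover. By \eqref{links}, the other four surgeries give the relations
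\[
mx_1+y_1=0,\quad x_1+(1-t)y_2=0,\quad x_2+(1-t^{-1})y_1=0,\quad nx_2+y_2=0.
\]
Eliminating $x_1,y_1,x_2$ leaves the single relation $y_2=N(1-t)(1-t^{-1})y_2$. The last claim follows from \eqref{relations}, because $1-t$ acts invertibly.
\end{proof}

Now let $r\geq2$, and let $M_r$ be the $r$-fold cyclic cover of $M$. The $r$-fold cover of $V$ is the exterior of an unknot $U_r\subset S^3$, whose meridian $\mu_r$ is the lift of $\mu^r$. It contains the framed link
\[
L_r=\bigcup_{j\in\Z_r}\big(C_1^j\cup C_2^j\cup D_1^j\cup D_2^j\big),
\]
whose linking numbers are given by \eqref{links} with $j$ read modulo $r$. Let $E_r$ be its linking matrix. The manifold $M_r$ is surgery on $U_r\cup L_r$, where $U_r$ has framing zero and has zero linking number with every component of $L_r$. The lifted disks form a connected C-complex for $L_r$ with $4r$ disks and $4r$ clasps. No disk meets more than three clasps.

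\begin{lemma}\label{cyclic}
We have $\rho^{(2)}(M,\pi_1(M)\to\Z_r)=\frac1r\sign E_r$.
\end{lemma}

\begin{proof}
Regard $U$ as a dotted circle, and let $X$ be the result of attaching $2$-handles to $S^1\times B^3$ along $C_1,C_2,D_1,D_2$. Then $\partial X=M$, and the map to $\Z_r$ extends over $X$. The intersection form of $X$ is $\left(\begin{smallmatrix}m&1\\1&0\end{smallmatrix}\right)\oplus\left(\begin{smallmatrix}n&1\\1&0\end{smallmatrix}\right)$, which has signature zero. The $r$-fold cover of $X$ is $S^1\times B^3$ with $2$-handles attached along $L_r$, and has intersection form $E_r$.
\end{proof}

\section{The unitary $\rho$-invariants of the cyclic covers}\label{sec:unitary}

We write $t^jx_i$ and $t^jy_i$ also for the meridians of $D_i^j$ and $C_i^j$ in $M_r$. Given a function $\chi$ which assigns values in $\R/\Z$ to $x_1,x_2,y_1,y_2$ and $ty_2$, put
\begin{equation}\label{defF}
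\begin{split}
F(\chi)={}&2m\,\beta(\chi x_1)+2n\,\beta(\chi x_2)-4\saw{\chi x_1}\saw{\chi y_1}-4\saw{\chi x_2}\saw{\chi y_2}\\
&-4\saw{\chi y_1}\saw{\chi y_2}+4\saw{\chi y_1}\saw{\chi(ty_2)}.
\end{split}
\end{equation}
This is the contribution of one period of $L_r$ to the last two sums in \eqref{CFform}.

\begin{proposition}\label{local}
There is a constant $C$, depending only on $m$ and $n$, with the following property. Let $r\geq2$, let $q>1$ be a prime power, and let $\chi:H_1(M_r)\to\frac1q\Z/\Z$ be a character with $\chi(\mu_r)=0$. Let $z$ be the number of components of $L_r$ whose meridians are sent to elements of order less than $q$. Then
\[
\Big|\rho(M_r,\chi)+\sign E_r-\sum_{j\in\Z_r}F(\chi\circ t^j)\Big|\leq C(1+z).
\]
\end{proposition}

\begin{proof}
Call the $z$ components in the statement \emph{bad}.

\emph{Step 1: removing $U_r$.} Let $Y$ be the result of surgery on $L_r$ alone. Then $H_1(M_r)=\Z\langle\mu_r\rangle\oplus H_1(Y)$. Let $Z$ be the cobordism from $Y$ to $M_r$ given by attaching a $2$-handle along $U_r$. Since $\chi(\mu_r)=0$, the character extends over $Z$. With twisted or untwisted coefficients, $H_2(Z,Y)$ has dimension at most one, and classes coming from $Y$ lie in the radical of the intersection form. Both signatures of $Z$ are therefore at most one in absolute value, and
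\[
|\rho(M_r,\chi)-\rho(Y,\chi)|\leq2.
\]

\emph{Step 2: doubling the bad components.} Form a framed link $L'$ from $L_r$ by adding, next to each bad component, its framed push-off, with the same orientation and framing. Sliding each new component over the old one turns it into a split zero-framed unknot. Hence surgery on $L'$ gives
\[
Y'=Y\,\#\,z(S^1\times S^2),
\]
and the linking matrix of $L'$ has the same signature as $E_r$. The meridian of a bad component, viewed in the summand $Y$, is homologous in $Y'$ to the sum of the meridians of its two copies.

If $\chi$ takes the value $\theta$ on the meridian of a bad component, assign the values $\frac1q$ and $\theta-\frac1q$ to the meridians of the two copies. Both have order $q$, because $q$ is a prime power and $\theta$ has order less than $q$. Keep the values of $\chi$ on the other meridians. The two copies have identical rows in the linking matrix, so the surgery relations involve only the sum of their meridians. We thus obtain a character $\chi'$ of $H_1(Y')$ which restricts to $\chi$ on $Y$.

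The $\rho$-invariant is additive under connected sum. It vanishes for $S^1\times S^2$, since every character extends over $S^1\times B^3$. So $\rho(Y',\chi')=\rho(Y,\chi)$.

\emph{Step 3: applying the surgery formula.} Every meridian of $L'$ has order $q$ under $\chi'$, so \eqref{CFform} applies. Below, the implied constants depend only on $m$ and $n$.

A C-complex $S'$ for $L'$ is obtained by taking a parallel copy of the disk of each bad component. If that component is $D_1^j$ or $D_2^j$, we also insert $|m|$ or $|n|$ clasps between the two copies, near their boundaries, to account for the framing. Each old clasp at a bad component is replaced by at most four clasps. So $S'$ is connected, and has $4r+z$ disks and $4r+O(z)$ clasps. By \eqref{betti},
\[
|\sigma_{L'}(\omega)|\leq b_1(S')\leq1+O(z).
\]

In the last two sums of \eqref{CFform} for $L'$, there are $O(z)$ nonzero terms which involve a copy of a bad component, and each is $O(1)$. Likewise, $O(z)$ terms of $\sum_jF(\chi\circ t^j)$ involve a bad component, and each is $O(1)$. By \eqref{links}, the remaining terms of the two expressions agree. Hence
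\[
\rho(Y',\chi')=-\sign E_r+\sum_{j\in\Z_r}F(\chi\circ t^j)+O(1+z).
\]
Together with Steps 1 and 2, this proves the proposition.
\end{proof}

\section{Computing the first-order signatures}\label{sec:L2}

We prove the following theorem.

\begin{theorem}\label{formula}
Let $K=K(m,n)$ with $mn\ne0$.
\begin{enumerate}
\item $\displaystyle\rho^1(K)=\frac13\Big(m+n+\frac1m+\frac1n\Big)$.
\item $A(K)$ has a nonzero proper submodule if and only if $mn=-h(h+1)$ for an integer $h\geq1$. In that case assume $m>0$, and write $m=ab$, $-n=a'b'$, $h=aa'$, $h+1=bb'$ with $a,a',b,b'$ positive integers. For each nonzero proper submodule $Q$,
\[
\rho(K,Q)=\frac13\Big(m+n+\Big(\frac1a+\frac1{a'}\Big)\Big(\frac1b-\frac1{b'}\Big)\Big).
\]
\end{enumerate}
\end{theorem}

Fix a proper submodule $Q\subset A(K)$, possibly zero. Let $B\subset A(K)/Q$ be the $\Z[\frac1{2N}]$-span of the image of the integral Alexander module. It is invariant under $t^{\pm1}$. The extreme coefficients of $\Delta_N$ equal $N$, so by Lemma~\ref{module} $B$ is finitely generated over $\Z[\frac1{2N}]$. Being torsion-free, it is free. The same lemma shows that $x_1,x_2,y_1,y_2$ are nonzero in $B$.

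Let $\epsilon:\pi_1(M)\to\Z$ be the abelianization. The homomorphism
\[
\phi:\pi_1(M)\to B\rtimes\Z,\qquad \phi(g)=\big([g\mu^{-\epsilon(g)}],\epsilon(g)\big),
\]
has kernel $\pi_Q$. So $\rho(K,Q)=\rho^{(2)}(M,\phi)$.

Let $p$ be a prime which does not divide $2N$ and for which none of $x_1,x_2,y_1,y_2$ lies in $pB$. All large primes qualify. Put $B_k=B/p^kB$, a finite group. Choose integers $2\leq r_1<r_2<\cdots$, each dividing the next, such that $t^{r_k}$ and $2^{r_k}$ act as the identity on $B_k$. Let
\[
\phi_k:\pi_1(M)\to B_k\rtimes\Z_{r_k}
\]
be the reduction of $\phi$. We write $\avg_k$ for the average over all characters $\chi$ of $B_k$.

\begin{lemma}\label{limit}
We have $\rho^{(2)}(M,\phi)=\lim_k\rho^{(2)}(M,\phi_k)$.
\end{lemma}

\begin{proof}
The manifold $M$ need not bound over $B\rtimes\Z$, so we enlarge the group. Let $\Gamma=B\rtimes\Z^2$, where the first generator of $\Z^2$ acts by $t$ and the second by multiplication by $2$. The second generator acts on $H_j(B;\Q)=\bigwedge^j(B\otimes\Q)$ by the scalar $2^j$. Hence $H_*(\Z^2;H_j(B;\Q))=0$ for $j>0$, and the Lyndon--Hochschild--Serre spectral sequence gives
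\[
H_3(\Gamma;\Q)=H_3(\Z^2;\Q)=0.
\]
The oriented bordism group $\Omega_3(\Gamma)\cong H_3(\Gamma;\Z)$ is therefore torsion. So for some $\ell\geq1$, the union of $\ell$ copies of $(M,\phi)$ bounds a compact connected $4$-manifold $W$ over $\Gamma$.

The kernels $\Gamma_k$ of the maps $\Gamma\to B_k\rtimes(\Z_{r_k})^2$ are nested normal subgroups of finite index with trivial intersection. The map $\pi_1(M)\to\Gamma/\Gamma_k$ has the same kernel as $\phi_k$. Now apply Proposition~\ref{approx} to $W$, subtract $\sigma(W)$, and divide by $\ell$.
\end{proof}

\begin{lemma}\label{finite}
With $C$ as in Proposition~\ref{local},
\[
\big|\rho^{(2)}(M,\phi_k)-\avg_kF(\chi)\big|\leq C\Big(\frac1{r_k}+\frac4p\Big).
\]
\end{lemma}

\begin{proof}
Write $r=r_k$. The restriction of $\phi_k$ to $\pi_1(M_r)$ is a homomorphism to $B_k$. It kills $\mu_r$, and sends the meridians $t^jx_i$ and $t^jy_i$ to the elements of the same names. Through it, we regard characters of $B_k$ as characters of $H_1(M_r)$.

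Since $B_k\rtimes\Z_r$ is finite, some number $\ell\geq1$ of copies of $(M,\phi_k)$ bound a $4$-manifold $W$ over this group. Let $W_r$ be its $\Z_r$-cover. Then
\[
\begin{split}
\ell\,\rho^{(2)}(M,\phi_k)&=\frac1r\avg_k\sigma(W_r,\chi)-\sigma(W)\\
&=\frac1r\avg_k\big(\sigma(W_r,\chi)-\sigma(W_r)\big)+\Big(\frac1r\sigma(W_r)-\sigma(W)\Big).
\end{split}
\]
The last term is $\ell\,\rho^{(2)}(M,\pi_1(M)\to\Z_r)$. By Lemma~\ref{cyclic}, it follows that
\begin{equation}\label{tower}
\rho^{(2)}(M,\phi_k)=\frac1r\avg_k\big(\rho(M_r,\chi)+\sign E_r\big).
\end{equation}

Apply Proposition~\ref{local} to each $\chi$, with $q=p^k$. Precomposition with $t$ permutes the characters of $B_k$, so $\avg_kF(\chi\circ t^j)=\avg_kF(\chi)$ for every $j$. Each of the $4r$ meridians of $L_r$ has order $q$ in $B_k$, by the choice of $p$. Its value is therefore uniformly distributed in $\frac1q\Z/\Z$, and has order less than $q$ for a proportion $1/p$ of the characters. Hence $\avg_kz=4r/p$. Substituting in \eqref{tower} gives the bound.
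\end{proof}

For nonzero $g,g'\in B$ we define a rational number $\kappa(g,g')$. If $g$ and $g'$ are linearly independent over $\Q$, put $\kappa(g,g')=0$. Otherwise write $g=\frac uvg'$ with $u,v$ coprime integers, and put $\kappa(g,g')=\frac1{uv}$.

\begin{lemma}\label{equi}
For nonzero $g,g'\in B$,
\[
\lim_k\avg_k\beta(\chi g)=\frac16,\qquad\lim_k\avg_k\saw{\chi g}\saw{\chi g'}=\frac{\kappa(g,g')}{12}.
\]
\end{lemma}

\begin{proof}
For integers $i,j$, the average of $\exp\big(2\pi\sqrt{-1}\,(i\chi g+j\chi g')\big)$ is $1$ if $ig+jg'\in p^kB$, and is $0$ otherwise. For large $k$ this condition is equivalent to $ig+jg'=0$. By Weyl's criterion, the distribution of $(\chi g,\chi g')$ converges weakly. The limit is Haar measure on $(\R/\Z)^2$ if $g$ and $g'$ are independent. Otherwise it is the image of Haar measure on $\R/\Z$ under $\xi\mapsto(u\xi,v\xi)$.

In both cases each coordinate is uniformly distributed. So the bounded functions being averaged are continuous almost everywhere, and the averages converge to the integrals. We have $\int_0^1\beta=\frac16$ and $\int_0^1\saw\xi\,d\xi=0$. Finally, the Fourier series $\saw\xi=-\sum_{j\geq1}\sin(2\pi j\xi)/(\pi j)$ gives, for coprime nonzero $u$ and $v$,
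\[
\int_0^1\saw{u\xi}\saw{v\xi}\,d\xi=\sum_{j\geq1}\frac1{2\pi^2uvj^2}=\frac1{12uv}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{formula}]
By \eqref{relations}, $\kappa(x_1,y_1)=-1/m$ and $\kappa(x_2,y_2)=-1/n$. So by \eqref{defF} and Lemma~\ref{equi}, $\avg_kF(\chi)$ converges to
\begin{equation}\label{general}
\frac13\Big(m+n+\frac1m+\frac1n+\kappa(y_1,ty_2)-\kappa(y_1,y_2)\Big).
\end{equation}
By Lemmas~\ref{limit} and~\ref{finite}, this number differs from $\rho(K,Q)$ by at most $4C/p$. Neither number depends on $p$, and $p$ can be taken arbitrarily large. Hence $\rho(K,Q)$ equals \eqref{general}.

If $Q=0$, then $y_2$ and $ty_2$ form a basis of $A(K)$ over $\Q$. The element $y_1=m(y_2-ty_2)$ is proportional to neither. Both $\kappa$ terms vanish, which proves (1).

A nonzero proper submodule exists exactly when $\Delta_N$ has a rational root. Its discriminant is $1-4N$, so this happens exactly when $N=-h(h+1)$ with $h\geq1$. The roots are then $h/(h+1)$ and $(h+1)/h$, and $t$ acts on the line $A(K)/Q$ by one of them. The factorization in (2) is given by $a=\gcd(m,h)$ and $b=\gcd(m,h+1)$. The fractions
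\[
\frac m{h+1}=\frac a{b'},\qquad\frac mh=\frac b{a'}
\]
are in lowest terms on the right, since $h$ and $h+1$ are coprime. By \eqref{relations},
\[
\begin{aligned}
y_1&=\tfrac a{b'}\,y_2=\tfrac b{a'}\,ty_2&&\text{if $t$ acts by }\tfrac h{h+1},\\
y_1&=-\tfrac b{a'}\,y_2=-\tfrac a{b'}\,ty_2&&\text{if $t$ acts by }\tfrac{h+1}h.
\end{aligned}
\]
In both cases $\kappa(y_1,ty_2)-\kappa(y_1,y_2)=\frac1{a'b}-\frac1{ab'}$. Adding $\frac1m+\frac1n=\frac1{ab}-\frac1{a'b'}$ gives $(\frac1a+\frac1{a'})(\frac1b-\frac1{b'})$, which proves (2).
\end{proof}

\begin{remark}
The theorem agrees with the values that can be found by other means. Part (1) vanishes for the amphichiral knots $K(m,-m)$, and part (2) vanishes for the ribbon knots with $m+n=\pm1$. For $T_n$ with $n=h(h+1)$, part (2) gives $(n-2)/3$. Up to sign this is $\rho^0$ of the $(h,h+1)$ torus knot \cite{Bor,Col}, which is a derivative of $T_n$, as predicted by \cite[Section 5]{CHL}.
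\end{remark}

\section{Pairing off the summands of a rationally slice knot}\label{sec:pairs}

For a submodule $Q\subseteq A(K)$, put
\[
\delta(K,Q)=\rho(K,Q)-\rho^0(K),
\]
so that $\delta(K,A(K))=0$. We begin with two consequences of standard arguments. The first uses the same cobordism as \cite[Proposition 3.5]{D1}.

\begin{lemma}\label{additive}
For any knots $K_1,\dots,K_s$ and any submodule $Q$ of $A(K_1\#\cdots\#K_s)=\bigoplus_jA(K_j)$,
\[
\rho(K_1\#\cdots\#K_s,Q)=\sum_j\rho\big(K_j,Q\cap A(K_j)\big).
\]
\end{lemma}

\begin{proof}
By induction we may take $s=2$. Put $J=K_1\#K_2$. Glue $M(K_1)\times[0,1]$ to $M(K_2)\times[0,1]$ along the surgery solid tori at level $1$. This gives a cobordism $Z$ from $M(K_1)\sqcup M(K_2)$ to $M(J)$, homotopy equivalent to the union of $M(K_1)$ and $M(K_2)$ along a meridian $\mu$. We have $H_1(Z)=\Z$ and $H_1(Z;\Lambda)=A(K_1)\oplus A(K_2)=A(J)$. So there is a homomorphism
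\[
\pi_1(Z)\to\Gamma=(A(J)/Q)\rtimes\Z
\]
whose restrictions to the boundary components define the three invariants in the statement.

With coefficients in the skew field of fractions of $\Q\Gamma$, the circle $\mu$ is acyclic. With rational coefficients, its first homology injects into that of $M(K_1)$. In both cases the Mayer--Vietoris sequence shows that $H_2(Z)$ is carried by the boundary. Thus $\sigma^{(2)}(Z)=\sigma(Z)=0$.
\end{proof}

\begin{lemma}\label{vanish}
Suppose that $J=K_1\#\cdots\#K_s$ is rationally slice. Then there are $c\geq1$ and a submodule $P=P^\perp$ of $A_c(J)=\bigoplus_jA_c(K_j)$ such that
\begin{equation}\label{allQ}
\sum_j\delta\big(K_j,Q\cap A(K_j)\big)=0
\end{equation}
for every submodule $Q$ of $A_c(J)$ which contains $P$.
\end{lemma}

\begin{proof}
Take $W$, $c$ and $P$ from Proposition~\ref{COTthm}. Put $H=H_1(W;\Lambda)$, and let $\iota:A_c(J)\to H$ be induced by inclusion. Let $\epsilon:\pi_1(W)\to\Z$ be the projection to $H_1(W)/\text{torsion}$, and choose $\tau$ with $\epsilon(\tau)=1$. Then $g\mapsto([g\tau^{-\epsilon(g)}],\epsilon(g))$ is a homomorphism
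\[
\pi_1(W)\to\big(H/\iota(Q)\big)\rtimes\Z
\]
to a poly-torsion-free-abelian group. Since $Q\supseteq P=\ker\iota$, we have $\iota^{-1}(\iota(Q))=Q$. So the restriction to $\pi_1(M(J))$ has kernel $\pi_{Q\cap A(J)}$, and Proposition~\ref{COTthm} gives $\rho(J,Q\cap A(J))=0$.

By Lemma~\ref{additive}, $\sum_j\rho(K_j,Q\cap A(K_j))=0$. The case $Q=A_c(J)$ reads $\sum_j\rho^0(K_j)=0$, and subtracting it gives \eqref{allQ}.
\end{proof}

The point of the next proof is to compare \eqref{allQ} for different submodules $Q$.

\begin{theorem}\label{pairing}
Let $K_1,\dots,K_s$ be knots whose Alexander polynomials have degree two, and suppose that $K_1\#\cdots\#K_s$ is rationally slice. Assume that $\rho(K_1,Q)\neq\rho^0(K_1)$ for every proper submodule $Q$ of $A(K_1)$. Then some $K_j$ with $j\neq1$ has the same Alexander polynomial as $K_1$ and satisfies
\[
\rho^1(K_1)+\rho^1(K_j)=\rho^0(K_1)+\rho^0(K_j).
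\]
\end{theorem}

\begin{proof}
Take $c$ and $P$ from Lemma~\ref{vanish}, and write $\A_j=A_c(K_j)$ and $\A=\bigoplus_j\A_j$.

An Alexander polynomial of degree two is $\Delta_N$ for a unique integer $N\neq0$. Its roots are the two distinct solutions of $t+t^{-1}=2-1/N$. So the polynomials $\Delta_N(t^c)$ are squarefree and pairwise coprime. If $K_j$ has polynomial $\Delta_N$, we may identify $A(K_j)$ with $\Lambda/(\Delta_N(t))$ and $\A_j$ with $\Lambda/(\Delta_N(t^c))$, the inclusion being $u(t)\mapsto u(t^c)$. In particular $\A$ is semisimple. For an irreducible polynomial $g$, a superscript $g$ will denote the $g$-primary part of a module. Every submodule of $\A$ is the direct sum of its primary parts.

Let $\Delta$ be the Alexander polynomial of $K_1$, and let $I$ be the set of $j$ for which $K_j$ has polynomial $\Delta$. Choose an irreducible factor $f$ of $\Delta(t^c)$, and put $\bar f(t)=f(t^{-1})$. We allow $f$ and $\bar f$ to be associates. For $g\in\{f,\bar f\}$, the module $\A_j^g$ is simple if $j\in I$, and is zero otherwise. The submodule $\A_j^f$ is orthogonal to every primary part of $\A_j$ other than $\A_j^{\bar f}$. Since $\Bl$ is nonsingular on $\A_j$, it follows that
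\begin{equation}\label{nonsing}
\Bl(v,w)\neq0\quad\text{for all nonzero }v\in\A_j^f\text{ and }w\in\A_j^{\bar f}.
\end{equation}
So $P$ cannot contain both $\A_1^f$ and $\A_1^{\bar f}$. Interchanging $f$ and $\bar f$ if necessary, we assume that $\A_1^f\not\subseteq P$. For $g\in\{f,\bar f\}$, define
\[
S^g=\{j\in I\ :\ \A_j^g\not\subseteq P\ \text{ and }\ \A_j^g\subseteq P+\A_1^g\}.
\]

\emph{Step 1: if $\A_1^g\not\subseteq P$, then $S^g$ contains $1$ and at least one other index.} Clearly $1\in S^g$. Let $Q$ be a submodule which contains $P$ and all the primary parts of $\A$ other than $\A^g$. If $\A_j^g\subseteq Q$, then $Q$ contains $\A_j$, and the $j$th term of \eqref{allQ} is zero. Otherwise $Q\cap A(K_j)$ is the proper submodule
\[
R_j=\{u\in A(K_j)\ :\ g\text{ divides }u(t^c)\},
\]
which does not depend on $Q$. Apply \eqref{allQ} to the smallest such $Q$ and to $Q+\A_1^g$, and subtract. The result is
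\[
\sum_{j\in S^g}\delta(K_j,R_j)=0.
\]
By hypothesis $\delta(K_1,R_1)\neq0$, so the sum has another term.

\emph{Step 2: $S^f=S^{\bar f}=\{1,j\}$ for some $j\neq1$.} If $j\in S^g$ and $j\neq1$, then $P$ contains an element $v_1+v_j$ with $v_1\in\A_1^g$ and $0\neq v_j\in\A_j^g$. Moreover $v_1\neq0$, because $\A_j^g$ is simple and is not contained in $P$.

By Step 1, $S^f\setminus\{1\}$ is nonempty. Take any $j$ in it, and let $v=v_1+v_j\in P^f$ be as above. By \eqref{nonsing}, no nonzero element of $\A_1^{\bar f}$ is orthogonal to $v$. Hence $\A_1^{\bar f}\not\subseteq P$, and Step 1 shows that $S^{\bar f}$ contains $1$ and another index. Take any $j'\in S^{\bar f}\setminus\{1\}$, with corresponding element $w=w_1+w_{j'}\in P^{\bar f}$. If $j\neq j'$, then
\[
\Bl(v,w)=\Bl(v_1,w_1)\neq0,
\]
which contradicts $P=P^\perp$. So $j=j'$. As both indices were arbitrary, this proves Step 2.

\emph{Step 3: the conclusion.} Let $\A'$ be the sum of the primary parts of $\A$ other than $\A^f$ and $\A^{\bar f}$. Put $Q_0=P+\A'$ and $Q_1=Q_0+\A_1$. By Step 2, $Q_0\cap\A_l=Q_1\cap\A_l$ for $l\notin\{1,j\}$. For $l\in\{1,j\}$, Step 2 gives $Q_1\supseteq\A_l$ and $Q_0\cap\A_l=\A'\cap\A_l$.

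We claim that $\A'\cap A(K_l)=0$ for $l\in I$. If $u(t^c)$ lies in $\A'$, it is divisible by $f$ and by $\bar f$. Let $\zeta$ be a root of $f$. Then $u$ vanishes at $\zeta^c$ and $\zeta^{-c}$, which are the two roots of $\Delta$. So $u=0$ in $A(K_l)$, as claimed.

Subtracting \eqref{allQ} for $Q_1$ from \eqref{allQ} for $Q_0$ now gives $\delta(K_1,0)+\delta(K_j,0)=0$, which is the assertion of the theorem.
\end{proof}

\section{Application: the linear independence of the twist knots}\label{sec:app}

We first record $\rho^0$ of a double twist knot. Put $N=mn$. If $N<0$, then $\Delta_N$ has no roots on the unit circle. The signature function vanishes, and $\rho^0(K(m,n))=0$.

If $N>0$, the roots of $\Delta_N$ are $e^{\pm\sqrt{-1}\vartheta_N}$, where $0<\vartheta_N<\pi$ and $2\cos\vartheta_N=2-1/N$. The signature function is zero on the arc between the roots which contains $1$. On the other arc it is $2\sgn(m)$, since the symmetrized Seifert matrix is definite. Hence
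\begin{equation}\label{rho0}
\rho^0(K(m,n))=2\sgn(m)\Big(1-\frac{\vartheta_N}\pi\Big)\qquad(N>0).
\end{equation}
For $N\geq2$ this number is irrational, because $2-1/N$ is not an algebraic integer.

\begin{proposition}\label{mirror}
Let $K_i=K(m_i,n_i)$ with $m_in_i\neq0$, for $1\leq i\leq s$, and suppose that $K_1\#\cdots\#K_s$ is rationally slice. If $|m_1+n_1|\geq2$, then $\{m_j,n_j\}=\{-m_1,-n_1\}$ for some $j$.
\end{proposition}

\begin{proof}
Put $N=m_1n_1$. The hypothesis excludes $N=-1$.

\emph{Case 1: $N=1$.} Here $K_1$ is a trefoil. The signature function of a rationally slice knot has no jumps \cite{ChaKo}. Only the summands with $m_in_i=1$ contribute to the jump at $e^{\pi\sqrt{-1}/3}$, and each contributes $2\sgn(m_i)$. So both $K(1,1)$ and $K(-1,-1)$ occur.

\emph{Case 2: $|N|\geq2$.} We check the hypothesis of Theorem~\ref{pairing}. By Theorem~\ref{formula}(1), every summand with $m_in_i=N$ has
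\begin{equation}\label{rho1}
\rho^1(K_i)=\frac{m_i+n_i}3\Big(1+\frac1N\Big).
\end{equation}
For $i=1$ this is a nonzero rational number, whereas $\rho^0(K_1)$ is zero or irrational. So $\rho^1(K_1)\neq\rho^0(K_1)$.

If $Q$ is a nonzero proper submodule of $A(K_1)$, then $N<0$ and $\rho^0(K_1)=0$. In the notation of Theorem~\ref{formula}(2),
\[
\Big|\Big(\frac1a+\frac1{a'}\Big)\Big(\frac1b-\frac1{b'}\Big)\Big|<2\leq|m_1+n_1|.
\]
So $\rho(K_1,Q)\neq0=\rho^0(K_1)$.

Theorem~\ref{pairing} now gives an index $j$ with $m_jn_j=N$ and
\[
\rho^1(K_1)+\rho^1(K_j)=\rho^0(K_1)+\rho^0(K_j).
\]
The left side is rational. The right side is either $0$ or, by \eqref{rho0}, the irrational number $2\rho^0(K_1)$. Hence both sides vanish, and \eqref{rho1} gives $m_j+n_j=-(m_1+n_1)$. The pairs $\{m_j,n_j\}$ and $\{-m_1,-n_1\}$ have the same sum and the same product, so they are equal.
\end{proof}

\begin{theorem}\label{main}
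The subgroup of $\conc$ generated by the double twist knots is
\[
\bigoplus_{K\in\D}\Z\langle K\rangle\ \oplus\ \bigoplus_{m\geq1}\Z_2\langle K(m,-m)\rangle .
\]
Its image in $\conc_\Q$ is free abelian with basis $\D$.
\end{theorem}

\begin{proof}
We have $K(m,n)=K(n,m)$, and $K(-m,-n)=-K(m,n)$ in $\conc$. In particular $2K(m,-m)=0$. If $mn=0$, then $K(m,n)$ is the unknot. If $m+n=\pm1$, then the genus one Seifert surface contains an unknotted curve which runs once over each band and has self-linking $m+n\mp1=0$. So $K(m,n)$ is ribbon. The listed knots therefore generate the subgroup.

Suppose that
\[
J=\sum_{K\in\D}c_KK+\sum_{m\geq1}\varepsilon_mK(m,-m)
\]
is rationally slice, where $c_K\in\Z$ and $\varepsilon_m\in\{0,1\}$ are almost all zero. Write $J$ as a connected sum of double twist knots, using $|c_K|$ copies of $K(-m,-n)$ when $K=K(m,n)$ has $c_K<0$. For $K(m,n)\in\D$, the parameter pairs $\{m,n\}$ and $\{-m,-n\}$ do not both occur in this sum. By Proposition~\ref{mirror}, neither occurs. So every $c_K$ is zero.

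If $J$ is slice, we must also show that every $\varepsilon_m$ is zero. The polynomials $\Delta_{-m^2}$ for $m\geq1$ are symmetric and pairwise coprime. They are irreducible, since $1+4m^2$ is not a square. No nonempty product of distinct ones satisfies the Fox--Milnor condition, so every $\varepsilon_m$ vanishes. This proves the first statement.

The knots $K(m,-m)$ are rationally slice \cite{Cha,Kaw}. So $\D$ generates the image in $\conc_\Q$, and we have shown that it is independent there.
\end{proof}

All the relations used in the first paragraph of this proof hold smoothly. Consequently, a connected sum of genus one two-bridge knots is topologically slice if and only if it is smoothly slice. Our computation depends on the chain structure of Section~\ref{sec:covers}, and we make no claim about two-bridge knots of higher genus.

\begin{corollary}\label{twist}
The twist knots $T_n$ with $n\in\Z\setminus\{0,1,2\}$ are linearly independent in $\conc_\Q$, and hence in $\conc$.
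\end{corollary}

\begin{proof}
For $n\geq3$, the knot $T_n=K(n,-1)$ belongs to $\D$. For $n\leq-1$, the knot $-T_n=K(-n,1)$ belongs to $\D$. These are distinct members of $\D$, so Theorem~\ref{main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bor} M. Borodzik, \emph{A rho-invariant of iterated torus knots}, arXiv:0906.3660.

\bibitem{CG} A. J. Casson and C. McA. Gordon, \emph{Cobordism of classical knots}, in: \`A la recherche de la topologie perdue, Progr. Math. 62, Birkh\"auser, 1986, 181--199.

\bibitem{Cha} J. C. Cha, \emph{The structure of the rational concordance group of knots}, Mem. Amer. Math. Soc. 189 (2007), no. 885.

\bibitem{ChaKo} J. C. Cha and K. H. Ko, \emph{Signatures of links in rational homology spheres}, Topology 41 (2002), 1161--1182.

\bibitem{CF} D. Cimasoni and V. Florens, \emph{Generalized Seifert surfaces and signatures of colored links}, Trans. Amer. Math. Soc. 360 (2008), 1223--1264.

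\bibitem{CHL} T. D. Cochran, S. Harvey and C. Leidy, \emph{Derivatives of knots and second-order signatures}, Algebr. Geom. Topol. 10 (2010), 739--787.

\bibitem{COT1} T. D. Cochran, K. E. Orr and P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003), 433--519.

\bibitem{COT2} T. D. Cochran, K. E. Orr and P. Teichner, \emph{Structure in the classical knot concordance group}, Comment. Math. Helv. 79 (2004), 105--123.

\bibitem{Col} J. Collins, \emph{The $L^2$ signature of torus knots}, arXiv:1001.1329.

\bibitem{D1} C. W. Davis, \emph{Von Neumann rho invariants and torsion in the topological knot concordance group}, Algebr. Geom. Topol. 12 (2012), 753--789.

\bibitem{D2} C. W. Davis, \emph{Computing the rho-invariants of links via the signature of colored links with applications to the linear independence of twist knots}, arXiv:1201.6068.

\bibitem{GS} R. E. Gompf and A. I. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

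\bibitem{Ilt} D. Iltgen, \emph{A lower bound on the stable $4$-genus of knots}, Algebr. Geom. Topol. 22 (2022).

\bibitem{Jiang} B. Jiang, \emph{A simple proof that the concordance group of algebraically slice knots is infinitely generated}, Proc. Amer. Math. Soc. 83 (1981), 189--192.

\bibitem{Kaw} A. Kawauchi, \emph{Rational-slice knots via strongly negative-amphicheiral knots}, Commun. Math. Res. 25 (2009), 177--192.

\bibitem{Kim} S.-G. Kim, \emph{Polynomial splittings of Casson--Gordon invariants}, Math. Proc. Cambridge Philos. Soc. 138 (2005), 59--78.

\bibitem{KK} S.-G. Kim and T. Kim, \emph{Polynomial splittings of metabelian von Neumann rho-invariants of knots}, Proc. Amer. Math. Soc. 136 (2008), 4079--4087.

\bibitem{Lee1} J. Lee, \emph{Obstructing two-torsion in the rational knot concordance group}, arXiv:2406.12761.

\bibitem{Lee2} J. Lee, \emph{Rational concordance of double twist knots}, arXiv:2504.07636.

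\bibitem{Lisca} P. Lisca, \emph{Sums of lens spaces bounding rational balls}, Algebr. Geom. Topol. 7 (2007), 2141--2164.

\bibitem{LN1} C. Livingston and S. Naik, \emph{Obstructing four-torsion in the classical knot concordance group}, J. Differential Geom. 51 (1999), 1--12.

\bibitem{LN2} C. Livingston and S. Naik, \emph{Knot concordance and torsion}, Asian J. Math. 5 (2001), 161--167.

\bibitem{LS} W. L\"uck and T. Schick, \emph{Approximating $L^2$-signatures by their compact analogues}, Forum Math. 17 (2005), 31--65.

\bibitem{Tam} A. Tamulis, \emph{Knots of ten or fewer crossings of algebraic order $2$}, J. Knot Theory Ramifications 11 (2002), 211--222.

\bibitem{Tof} E. Toffoli, \emph{The Atiyah--Patodi--Singer rho invariant and signatures of links}, arXiv:2011.00525.

\end{thebibliography}

\end{document}
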